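\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[matrix,arrow]{xy}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mtheorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary\,A}
\newtheorem*{proposition*}{Proposition\,B}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{t}}

\title{Rost nilpotence fails for cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rost nilpotence holds for a smooth projective variety if every endomorphism of its Chow motive that vanishes over a field extension is nilpotent.
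We show that it fails for some smooth cubic hypersurfaces over $\mathbb{Q}$, in dimension $6$ and in every dimension $n\geqslant 8$.
\end{abstract}

\maketitle

All fields below have characteristic zero. A $p$-adic field is a finite extension of $\mathbb{Q}_p$, and the prime $p$ is always odd.

\section{Introduction}
\label{section:introduction}

Let $X$ be a smooth projective variety of dimension $n$ over a field $\Bbbk$.
The group $\CH_n(X\times X)$ is a ring under composition of correspondences, namely the endomorphism ring of the Chow motive of $X$.
One says that $X$ satisfies \emph{Rost nilpotence} if every element of this ring that vanishes over some extension of $\Bbbk$ is nilpotent.
This property is the basic tool for descending motivic decompositions from $\overline{\Bbbk}$ to $\Bbbk$.
Rost proved it for quadrics \cite{Rost,Brosnan}, and the resulting decomposition of Pfister quadrics enters Voevodsky's proof of the Milnor conjecture.

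Rost nilpotence is also known for projective homogeneous varieties \cite{CGM}, for surfaces \cite{Gille2010,Gille2014,RosenschonSawant}, and for some threefolds \cite{RosenschonSawant,Diaz}. Uniform bounds on the nilpotence exponent are studied in \cite{Kumallagov}.
Rosenschon and Sawant proved an \'etale analogue for all smooth projective varieties, and recorded the expectation that the original statement holds in the same generality \cite{RosenschonSawant}.
In the negative direction, Voisin observed that a complex threefold found by Ottem carries a non-zero homologically trivial idempotent \cite[Proposition~3.1]{Ottem}. That idempotent does not contradict Rost nilpotence, since it survives in every extension of $\mathbb{C}$.

We ask whether Rost's theorem extends from quadrics to hypersurfaces of higher degree. It does not extend even to cubics.

\begin{mtheorem*}
Let $\Bbbk$ be a subfield of a $p$-adic field, and suppose that $n=6$ or $n\geqslant 8$.
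Then there are a smooth cubic hypersurface $X\subset\mathbb{P}^{n+1}_{\Bbbk}$, a biquadratic extension $L/\Bbbk$, and a correspondence $\varepsilon\in\CH_n(X\times X)$ such that
$$
\varepsilon\circ\varepsilon=\varepsilon,\qquad \varepsilon\ne 0,\qquad \varepsilon_L=0.
$$
In other words, the integral Chow motive of $X$ has a non-zero direct summand that vanishes over $L$.
\end{mtheorem*}

The theorem applies to all finitely generated fields by \cite{Cassels}. The cubics are given by explicit equations, and for $\Bbbk=\mathbb{Q}$ one can take $L=\mathbb{Q}(\sqrt{2},\sqrt{5})$.
Our construction does not reach the dimensions $n\leqslant 5$ and $n=7$, and we make no claim about them.

\begin{corollary*}
Let $\Bbbk$ and $n$ be as in the Main Theorem, and let $d$ be a positive odd multiple of $3$.
Then there is a smooth hypersurface of degree $d$ in $\mathbb{P}^{n+1}_{\Bbbk}$ for which Rost nilpotence fails, both with integral coefficients and with coefficients in $\mathbb{Z}/2\mathbb{Z}$.
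\end{corollary*}

The Lefschetz theorem severely restricts the summands of the motive of a smooth hypersurface, so one cannot simply transplant a motive from another variety.
We use cubics of the form $f_1(x)+f_2(y)=0$. The inductive structure of Shioda and Katsura \cite{ShiodaKatsura} shows that, away from the prime $3$, their motives contain the tensor product of the primitive motives of $\{f_1=0\}$ and $\{f_2=0\}$, up to a twist.
We then find two cubic surfaces split by $L$ such that the tensor product of their $\mathrm{E}_6$-lattices is a free $\mathbb{Z}_{(2)}[\Gal(L/\Bbbk)]$-module.
This free module accounts for the whole tensor product of motives over $L$. Over $\Bbbk$ something is left over, and we detect it using the following result.

\begin{proposition*}
Let $K$ be a $p$-adic field with valuation $v$, extended to $\mathbb{P}^1(\overline{K})$ by $v(0)=+\infty$ and $v(\infty)=-\infty$, and let $\alpha<\beta$ be real numbers.
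For $1\leqslant i\leqslant m$, let $V_i$ be a projective variety over $K$ with a morphism $r_i\colon V_i\to\mathbb{P}^1$. Suppose that
\begin{itemize}
\item[$(1)$] no closed point $x\in V_i$ of odd degree satisfies $\alpha<v(r_i(x))<\beta$,
\item[$(2)$] there are points $P_i,Q_i\in V_i(K)$ with $v(r_i(P_i))\geqslant\beta$ and $v(r_i(Q_i))\leqslant\alpha$.
\end{itemize}
Then the zero-cycle $(P_1-Q_1)\times\cdots\times(P_m-Q_m)$ is not zero in $\CH_0(V_1\times\cdots\times V_m)/2$.
\end{proposition*}

Proposition\,B is modelled on the real case, where the parity of a zero-cycle on each connected component of the real locus is invariant under rational equivalence \cite{CTIschebeck}.
For earlier examples of zero-cycles on $p$-adic conic bundles that the Brauer group does not detect, see \cite{ParimalaSuresh}.

In Section~\ref{section:main}, we construct the cubics and deduce the Main Theorem and Corollary\,A from Proposition\,B and Theorem~\ref{theorem:sum}.
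Section~\ref{section:cycles} is devoted to Proposition\,B.
Theorem~\ref{theorem:sum}, the version of the Shioda--Katsura construction that we need, is proved in Appendix~\ref{section:sum}.

\section{Proof of the Main Theorem}
\label{section:main}

Let $K$ be the closure of $\Bbbk$ in a $p$-adic field that contains it. Then $K$ is a $p$-adic field. Let $v$ be its normalized valuation.
Since $\Bbbk$ is dense in $K$, we can choose $a,b\in\Bbbk$ such that $a$ is a unit whose residue class is not a square, and $v(b)=1$.
Set $L=\Bbbk(\sqrt{a},\sqrt{b})$. The group $G=\Gal(L/\Bbbk)\simeq(\mathbb{Z}/2\mathbb{Z})^2$ is generated by
\begin{align*}
\sigma\colon(\sqrt{a},\sqrt{b})&\mapsto(\sqrt{a},-\sqrt{b}),\\
\tau\colon(\sqrt{a},\sqrt{b})&\mapsto(-\sqrt{a},\sqrt{b}).
\end{align*}
For $\Bbbk=\mathbb{Q}$, one can take $K=\mathbb{Q}_5$, $a=2$ and $b=5$.

We work with Chow motives with coefficients in $R=\mathbb{Z}_{(2)}$, using the covariant conventions of \cite[Chapter~XII]{EKM}.
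Thus $\hh(\mathbb{P}^1)=R\oplus R(1)$ and $\CH_i(M)=\Hom(R(i),M)$.
If $Y\subset\mathbb{P}^{m+1}$ is a smooth cubic hypersurface of dimension $m\geqslant 0$ with hyperplane class $H$, then
\begin{equation}
\label{equation:projector}
\pi_Y=\Delta_Y-\frac{1}{3}\sum_{j=0}^{m}H^j\times H^{m-j}
\end{equation}
is a projector. We denote its image, the primitive motive of $Y$, by $\pp(Y)$. Note that $\pi_Y$ fixes every zero-cycle class of degree zero.

We start with a family of cubic surfaces. Let $\theta_1,\theta_2,\theta_3,\theta_4$ be elements of $L$ whose squares $\chi_i=\theta_i^2$ lie in $\Bbbk$, and suppose that the eight numbers
\begin{equation}
\label{equation:eight}
\pm\theta_1\pm\theta_2,\qquad \pm\theta_3\pm\theta_4
\end{equation}
are distinct. Set $c=(\chi_1-\chi_2)(\chi_3-\chi_4)$ and $D(u)=D_{12}(u)D_{34}(u)$, where
$$
D_{ij}(u)=(u-\chi_i-\chi_j)^2-4\chi_i\chi_j=\big(u-(\theta_i+\theta_j)^2\big)\big(u-(\theta_i-\theta_j)^2\big).
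$$
Then $D$ has four distinct roots, and $D(0)=c^2\ne 0$. Let $S\subset\mathbb{P}^3_{u,y,w,z}$ be the cubic surface that is given in the chart $z=1$ by
$$
w^2=uy^2+2cy-\frac{D(u)-c^2}{u}.
$$
For $u\ne 0$, this equation is equivalent to
\begin{equation}
\label{equation:conic}
(uy+c)^2-uw^2=D(u).
\end{equation}

\begin{lemma}
\label{lemma:surface}
The surface $S$ is smooth, and $S_L$ is the blowup of $\mathbb{P}^2_L$ in six $L$-points.
There are pairwise orthogonal roots $\alpha_1,\alpha_2,\alpha_3,\alpha_4\in K_S^\perp\subset\Pic(S_L)$ such that every $g\in G$ acts on $\Pic(S_L)$ by
\begin{equation}
\label{equation:action}
g(x)=x+\sum_{i\,:\,g(\theta_i)=-\theta_i}(x\cdot\alpha_i)\alpha_i.
\end{equation}
Modulo $2$, the only linear relation among these roots is $\alpha_1+\alpha_2+\alpha_3+\alpha_4=0$.
\end{lemma}

\begin{proof}
In the chart $z=1$, the surface is smooth where $u\ne 0$ by \eqref{equation:conic}, because $D$ has simple roots. It is smooth where $u=0$, because $c\ne 0$.
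The plane $z=0$ cuts out the curve $u(y-u)(y+u)=0$, which is singular only at $[0:0:1:0]$. The surface is smooth at this point, since its equation contains the monomial $zw^2$.

Projection from the line $\{u=z=0\}$ gives a conic bundle $u\colon S\to\mathbb{P}^1$.
Its fiber over $\infty$ consists of two lines defined over $\Bbbk$. For each number $\rho$ in \eqref{equation:eight}, the surface $S_L$ contains the line
$$
\ell_\rho=\big\{u=\rho^2z,\ \rho^2y+cz=\rho w\big\},
$$
and the fiber over $\rho^2$ is $\ell_\rho+\ell_{-\rho}$. This accounts for all five singular fibers.
Their components together with $K_S$ span $\Pic(S_{\overline{\Bbbk}})\otimes\mathbb{Q}$, so all $27$ lines are defined over $L$. Contracting six disjoint lines, we obtain $\mathbb{P}^2_L$.

Let $F$ be the class of a fiber, and let $e_1,e_2,e_3,e_4$ be the classes of $\ell_{\theta_1+\theta_2}$, $\ell_{\theta_1-\theta_2}$, $\ell_{\theta_3+\theta_4}$, $\ell_{\theta_3-\theta_4}$. Then
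$$
\alpha_1=F-e_1-e_2,\qquad \alpha_2=e_1-e_2,\qquad \alpha_3=F-e_3-e_4,\qquad \alpha_4=e_3-e_4
$$
are pairwise orthogonal roots. The reflection $x\mapsto x+(x\cdot\alpha_i)\alpha_i$ permutes the eight lines $\ell_\rho$ by changing the sign in front of $\theta_i$. It fixes $K_S$ and the two lines over $\infty$.
Since $g(\ell_\rho)=\ell_{g(\rho)}$, we get \eqref{equation:action}.
Intersecting with $e_1,\ldots,e_4$ and with a section of the conic bundle, we see that $F,e_1,\ldots,e_4$ are linearly independent modulo $2$. This gives the last assertion.
\end{proof}

We need two of these surfaces and one plane cubic. Each comes with a morphism $r$ to $\mathbb{P}^1$.

\begin{example}
\label{example:S1}
Let $S_1$ be the surface obtained from
$$
(\theta_1,\theta_2,\theta_3,\theta_4)=\big(\sqrt{a},\ \sqrt{a}\sqrt{b},\ \sqrt{a},\ b^4\sqrt{b}\big).
$$
The numbers \eqref{equation:eight} are distinct. We have $\chi_3=a$, $\chi_4=b^9$ and $D_{12}(\chi_3)=a^2b(b-4)$. Set $r=u-\chi_3-\chi_4$.
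\end{example}

\begin{example}
\label{example:S2}
Let $S_2$ be the surface obtained from
$$
(\theta_1,\theta_2,\theta_3,\theta_4)=\Big(\frac{b+1}{2}\sqrt{b},\ \frac{b-1}{2}\sqrt{b},\ b\sqrt{a},\ b^4\sqrt{a}\sqrt{b}\Big).
$$
The numbers \eqref{equation:eight} are again distinct. We have $\chi_3=ab^2$, $\chi_4=ab^9$ and $D_{12}(u)=(u-b)(u-b^3)$, so that $D_{12}(\chi_3)=b^3(ab-1)(a-b)$. Set $r=u-\chi_3-\chi_4$.
\end{example}

\begin{example}
\label{example:E}
Let $E$ be the smooth plane cubic with affine equation $y^2=(r+a)(r^2+ab^8)$. The coordinate $r$ defines a morphism $E\to\mathbb{P}^1$.
\end{example}

Set $\Lambda_i=K_{S_i}^\perp\otimes R\subset\Pic(S_{i,L})\otimes R$. Since $K_{S_i}^2=3$ is invertible in $R$, this is a unimodular orthogonal summand of rank $6$.
The next lemma is an instance of Carlson's theorem that modules with disjoint rank varieties have projective tensor product \cite{Carlson}. We check it directly.

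\begin{lemma}
\label{lemma:free}
The $R[G]$-module $\Lambda_1\otimes\Lambda_2$ is free of rank $9$.
\end{lemma}

\begin{proof}
Let $V=\Lambda_1/2\Lambda_1$, and let $U\subset V$ be the span of the four roots from Lemma~\ref{lemma:surface}.
Then $U$ is totally isotropic of dimension $3$, so $V/U$ is dual to $U$.
By \eqref{equation:action}, an element $g\in G$ acts on $V$ as $1+n_g$, where $n_g$ vanishes on $U$ and takes values in $U$.
Thus $n_gn_h=0$ for all $g,h\in G$, and $n_g$ induces a map $B_g\colon V/U\to U$.
We use primes for the same objects attached to $S_2$.

Any three of the four roots form a basis of $U$. Hence $B_g$ is invertible whenever $g$ changes the signs of exactly three of the $\theta_i$, and the same holds for $B_g^\prime$.
For $S_2$, the element $\sigma$ changes the signs of $\theta_1,\theta_2,\theta_4$, so $B^\prime_\sigma$ is invertible.
For $S_1$, the element $\tau$ changes the signs of $\theta_1,\theta_2,\theta_3$, and $\sigma$ changes the signs of $\theta_2,\theta_4$.
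In the basis $\alpha_1,\alpha_2,\alpha_3$ of $U$ and the dual basis of $V/U$, we find
$$
B_\tau=\begin{pmatrix}1&0&0\\0&1&0\\0&0&1\end{pmatrix},\qquad
B_\sigma=\begin{pmatrix}1&1&1\\1&0&1\\1&1&1\end{pmatrix}.
$$
The cube of the second matrix is zero over $\mathbb{F}_2$. So $B_\tau^{-1}B_\sigma$ is nilpotent.

The element $\nu=(1+\sigma)(1+\tau)$ acts on $V\otimes V^\prime$ as $n_\tau\otimes n^\prime_\sigma+n_\sigma\otimes n^\prime_\tau$, because all other terms contain a product $n_\sigma n_\tau$ or $n^\prime_\sigma n^\prime_\tau$.
Its rank is therefore the rank of
$$
B_\tau\otimes B^\prime_\sigma+B_\sigma\otimes B^\prime_\tau=\big(B_\tau\otimes B^\prime_\sigma\big)\circ\Big(1+B_\tau^{-1}B_\sigma\otimes (B^\prime_\sigma)^{-1}B^\prime_\tau\Big).
$$
The first factor is invertible and the second is unipotent, so the rank is $9$.

Choose nine elements of $\Lambda_1\otimes\Lambda_2$ whose images under $\nu$ are linearly independent modulo $2$.
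They define a homomorphism $R[G]^{9}\to\Lambda_1\otimes\Lambda_2$.
Its reduction modulo $2$ is injective on the socle $\nu\,\mathbb{F}_2[G]^9$, hence injective. Both sides are free $R$-modules of rank $36$, so the homomorphism is an isomorphism.
\end{proof}

\begin{lemma}
\label{lemma:splitting}
There is a motive $N$ over $\Bbbk$ such that $N_L=0$ and
$$
\pp(S_1)\otimes\pp(S_2)\simeq\hh(\Spec L)(2)^{\oplus 9}\oplus N.
$$
\end{lemma}

\begin{proof}
Set $T=\pp(S_1)\otimes\pp(S_2)$ and $A=\hh(\Spec L)(2)^{\oplus 9}$.
By Lemma~\ref{lemma:surface} and the blowup formula, we have $\pp(S_i)_L\simeq R(1)^{\oplus 6}$ and $\CH_1(\pp(S_i)_L)=\Lambda_i$.
Thus $T_L$ and $A_L$ are both isomorphic to $R(2)^{\oplus 36}$, and there are isomorphisms of $G$-modules
$$
\CH_2(T_L)\simeq\Lambda_1\otimes\Lambda_2,\qquad \CH_2(A_L)\simeq R[G]^9.
$$
Morphisms between sums of copies of $R(2)$ are the same as linear maps between their groups $\CH_2$.
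So Lemma~\ref{lemma:free} gives mutually inverse $G$-invariant morphisms $A_L\to T_L$ and $T_L\to A_L$.

For any variety $Y$ over $\Bbbk$, the scheme $(Y\times\Spec L)_L$ is a disjoint union of four copies of $Y_L$ that are permuted simply transitively by $G$.
Hence, for every motive $M$ over $\Bbbk$, base change gives bijections
$$
\Hom(A,M)\simeq\Hom(A_L,M_L)^G,\qquad \Hom(M,A)\simeq\Hom(M_L,A_L)^G.
$$
Our two morphisms therefore descend to $\varphi\colon A\to T$ and $\psi\colon T\to A$. Taking $M=A$, we see that $\psi\circ\varphi=\id_A$.
The image $N$ of the projector $\id_T-\varphi\circ\psi$ has the required properties.
\end{proof}

To show that $N\ne 0$, we pass to the field $K$.

\begin{lemma}
\label{lemma:gap}
Over $K$, each of the varieties $S_1$, $S_2$, $E$ with its morphism $r$ satisfies conditions $(1)$ and $(2)$ of Proposition\,B for $\alpha=3$ and $\beta=4$.
\end{lemma}

\begin{proof}
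Let $K^\prime/K$ be an extension of odd degree, and let $\Gamma\subset\mathbb{Q}$ be its value group.
The residue degree and the ramification index are odd. So $a$ is not a square in the residue field of $K^\prime$, and $2\Gamma$ contains no odd integers.
In particular, we have $v(s^2-at^2)=2\min\{v(s),v(t)\}$ for all $s,t\in K^\prime$.

Consider $S_1$ or $S_2$. By Examples~\ref{example:S1} and \ref{example:S2}, the polynomial $D_{12}$ has integral coefficients, $\chi_3/a$ is a square, and
$$
v(\chi_3)\in\{0,2\},\qquad v(\chi_4)=9,\qquad v\big(D_{12}(\chi_3)\big)\in\{1,3\}.
$$
Take $r\in K^\prime$ with $v(r)>3$, and set $u=r+\chi_3+\chi_4$. Then $v(u-\chi_3)>3$.
It follows that $u/a$ is a non-zero square in $K^\prime$, and that $v(D_{12}(u))=v(D_{12}(\chi_3))$ is an odd integer.
By \eqref{equation:conic}, the fiber over $r$ is isomorphic to the conic
\begin{equation}
\label{equation:fiber}
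s^2-at^2=D_{12}(u)\big(r^2-4\chi_3\chi_4\big)z^2.
\end{equation}
If $v(r)<4$, then the coefficient of $z^2$ has valuation $v(D_{12}(u))+2v(r)\notin 2\Gamma$, so the conic has no $K^\prime$-points. This proves $(1)$.
If $K^\prime=K$ and $r=0$, then the coefficient of $z^2$ has even valuation. It is therefore a norm from the unramified extension $K(\sqrt{a})$, so \eqref{equation:fiber} has a $K$-point.
The fiber over $r=\infty$ also has $K$-points. This proves $(2)$.

Now consider $E$. If $r\in K^\prime$ and $3<v(r)<4$, then $(r+a)(r^2+ab^8)$ equals $ar^2$ times a unit congruent to $1$, so it is not a square. This proves $(1)$.
The point $(r,y)=(0,ab^4)$ and the point at infinity give $(2)$.
\end{proof}

\begin{lemma}
\label{lemma:nonzero}
The motives $N$ and $N\otimes\pp(E)$ are not zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:gap} and Proposition\,B, there are zero-cycles $z_1$, $z_2$, $z_3$ of degree zero on $S_{1,K}$, $S_{2,K}$, $E_K$ such that the classes of $z_1\times z_2$ and $z_1\times z_2\times z_3$ are not zero modulo $2$.
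These classes are fixed by the products of the projectors \eqref{equation:projector}. In the notation of the proof of Lemma~\ref{lemma:splitting}, we get
$$
\CH_0(T_K)\ne 0,\qquad \CH_0\big((T\otimes\pp(E))_K\big)\ne 0.
$$
On the other hand, $\CH_0(A_K)$ and $\CH_0((A\otimes\pp(E))_K)$ vanish, being groups of cycles of dimension $-2$. Since $T\simeq A\oplus N$, the assertion follows.
\end{proof}

The last lemma takes us back to integral coefficients.

\begin{lemma}
\label{lemma:integral}
Let $X$ be a smooth projective variety of dimension $n$ over $\Bbbk$. Suppose that $\hh(X)$ has a non-zero direct summand that vanishes over $L$.
Then there is an idempotent $\varepsilon\in\CH_n(X\times X)$ such that $\varepsilon_L=0$ and $\varepsilon$ is not divisible by $2$.
\end{lemma}

\begin{proof}
Let $\varepsilon\in\CH_n(X\times X)\otimes R$ be the projector onto this summand. Since $\varepsilon_L=0$, taking the norm gives $4\varepsilon=0$.
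For any abelian group $B$, the $2$-primary torsion subgroup of $B$ maps isomorphically onto the torsion subgroup of $B\otimes R$.
So $\varepsilon$ comes from a unique $2$-primary torsion element of $\CH_n(X\times X)$. This element is again a non-zero idempotent, it is killed by $4$, and it vanishes over $L$.
If $\varepsilon=2\gamma$, then $\varepsilon=\varepsilon\circ\varepsilon\circ\varepsilon=\gamma\circ 4\varepsilon\circ\gamma=0$, which is a contradiction.
\end{proof}

We can now prove the Main Theorem. Since $n=6$ or $n\geqslant 8$, we can write $n+2=8+3\delta+2m$ with $\delta\in\{0,1\}$ and $m\geqslant 0$.
Let $f_1$, $f_2$, $f_3$ be cubic forms that define $S_1$, $S_2$, $E$, written in disjoint sets of variables. Set
$$
X=\Big\{f_1+f_2+\delta f_3+\sum_{j=1}^{m}x_jy_j(x_j+y_j)=0\Big\}\subset\mathbb{P}^{n+1},
$$
where the $x_j$ and $y_j$ are new variables, and the variables of $f_3$ are omitted if $\delta=0$.
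The form $xy(x+y)$ defines three rational points, whose primitive motive is $R\oplus R$.
Applying Theorem~\ref{theorem:sum} repeatedly, we see that $X$ is smooth and that
$$
N\otimes\pp(E)^{\otimes\delta}(1+\delta+m)
$$
is a direct summand of $\hh(X)$. This summand vanishes over $L$ by Lemma~\ref{lemma:splitting}, and it is not zero by Lemma~\ref{lemma:nonzero}.
The Main Theorem now follows from Lemma~\ref{lemma:integral}.

To prove Corollary\,A, write $d=3e$. By Bertini's theorem, we can choose coordinates $t_0,\ldots,t_{n+1}$ on $\mathbb{P}^{n+1}_{\Bbbk}$ such that $X$ is transversal to all coordinate subspaces.
Let $X^\prime$ be the preimage of $X$ under the map $[t_0:\cdots:t_{n+1}]\mapsto[t_0^e:\cdots:t_{n+1}^e]$.
Then $X^\prime$ is a smooth hypersurface of degree $d$, and $X^\prime\to X$ is finite of odd degree $e^{n+1}$.
Hence $\hh(X)$ is a direct summand of $\hh(X^\prime)$. By Lemma~\ref{lemma:integral}, the hypersurface $X^\prime$ carries an integral idempotent that vanishes over $L$ and is not zero modulo $2$.

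\section{Proof of Proposition\,B}
\label{section:cycles}

We may assume that $v(K^\times)=\mathbb{Z}$. We first treat one function on one curve.

\begin{lemma}
\label{lemma:curve}
Let $C$ be a smooth projective irreducible curve over $K$, let $s\in K(C)$, and let $\alpha<\beta$ be real numbers.
Suppose that no closed point $x\in C$ of odd degree satisfies $\alpha<v(s(x))<\beta$. Then, for every $g\in K(C)^\times$, the integer
$$
\sum_{x\,:\,v(s(x))\geqslant\beta}\mathrm{ord}_x(g)\deg(x)
$$
is even.
\end{lemma}

\begin{proof}
We may assume that $g\colon C\to\mathbb{P}^1$ is finite. Let
$$
F(T,U)=\sum_jF_j(T)U^j=\sum_{i,j}F_{ij}T^iU^j\in K[T,U]
$$
be the equation of the divisor $(g,s)_*[C]$ on $\mathbb{P}^1\times\mathbb{P}^1$. Let $l$ be its degree in $T$, and set $F_j(\infty)=F_{lj}$.
For every $\lambda\in\mathbb{P}^1(\overline{K})$, the polynomial $\sum_jF_j(\lambda)U^j$ is not zero, and its roots are the finite values of $s$ on the fiber $g^{-1}(\lambda)$, counted with multiplicities.

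For $\rho\in\mathbb{R}$, let $n(\lambda,\rho)$ be the number of geometric points $x\in g^{-1}(\lambda)$ with $v(s(x))>\rho$, counted with multiplicities.
The theory of Newton polygons gives the following:
\begin{itemize}
\item[$(*)$] if $v(F_j(\lambda))+j\rho$ attains its minimum at exactly one index $j$, then this index is $n(\lambda,\rho)$.
\end{itemize}

Suppose that $\lambda$ is defined over an extension $K^\prime/K$ of odd degree.
By assumption, the points of $g^{-1}(\lambda)$ with $\alpha<v(s(x))<\beta$ form $\Gal(\overline{K}/K^\prime)$-orbits of even length. Both $v(s(x))$ and the multiplicity are constant on each orbit.
So the parity of $n(\lambda,\rho)$ is the same for all $\rho\in(\alpha,\beta)$, and it equals the parity of the number of points with $v(s(x))\geqslant\beta$.
Denote it by $n(\lambda)\in\mathbb{Z}/2\mathbb{Z}$. We have to show that $n(0)=n(\infty)$.

For $t\in\mathbb{R}$ and $F_j\ne 0$, set
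$$
\mu_j(t)=\min_i\big(v(F_{ij})+it\big).
$$
Let $\Sigma$ be the set of $t\in\mathbb{Z}_{(2)}$ for which each of these minima is attained only once.
It omits finitely many elements of $\mathbb{Z}_{(2)}$, so it is dense in $\mathbb{R}$.
For $t\in\Sigma$, choose an element $\lambda_t$ of valuation $t$ in an extension of $K$ of odd degree, for instance a power of an odd root of a uniformizer.
Then $v(F_j(\lambda_t))=\mu_j(t)$ for all $j$.

Fix $t_0\in\mathbb{R}$, and choose $\rho\in(\alpha,\beta)$ such that $\mu_j(t_0)+j\rho$ attains its minimum at exactly one index $j_0$. Only finitely many $\rho$ are excluded.
Since the functions $\mu_j$ are continuous, $(*)$ gives $n(\lambda_t,\rho)=j_0$ for all $t\in\Sigma$ close to $t_0$.
Thus $t\mapsto n(\lambda_t)$ extends to a locally constant function on $\mathbb{R}$, which must be constant.

As $t\to+\infty$, the function $\mu_j(t)$ tends to $v(F_j(0))\in\mathbb{R}\cup\{+\infty\}$.
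Choose $\rho\in(\alpha,\beta)$ such that $v(F_j(0))+j\rho$ attains its minimum at exactly one index. Then $(*)$ gives $n(\lambda_t,\rho)=n(0,\rho)$ for $t\gg 0$.
As $t\to-\infty$, the function $\mu_j(t)-lt$ tends to $v(F_j(\infty))$, and the same argument gives $n(\lambda_t)=n(\infty)$ for $t\ll 0$. Hence $n(0)=n(\infty)$.
\end{proof}

Now let $V=V_1\times\cdots\times V_m$, and regard $r_1,\ldots,r_m$ as morphisms $V\to\mathbb{P}^1$.
Call a closed point $x\in V$ \emph{small} if $v(r_i(x))\geqslant\beta$ for all $i$. For a zero-cycle on $V$, set
$$
\Phi\Big(\sum_x n_xx\Big)=\sum_{x\ \mathrm{small}}n_x\deg(x)\in\mathbb{Z}/2\mathbb{Z}.
$$
The only small point in the support of $(P_1-Q_1)\times\cdots\times(P_m-Q_m)$ is $(P_1,\ldots,P_m)$, so $\Phi$ takes the value $1$ on this cycle.
It remains to show that $\Phi$ vanishes on cycles rationally equivalent to zero.

Let $\eta\colon C\to V$ be the normalization of an irreducible curve in $V$, and let $g\in K(C)^\times$.
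If some $r_i\circ\eta$ is identically $\infty$, then $\eta(C)$ contains no small points, and there is nothing to prove.
Otherwise, we regard $r_1,\ldots,r_m$ as elements of $K(C)$.
Choose a unit $a\in K$ whose residue class is not a square. If $x\in C$ is a closed point of odd degree, then
\begin{equation}
\label{equation:min}
v\big((h_1^2-ah_2^2)(x)\big)=2\min\big\{v(h_1(x)),v(h_2(x))\big\}
\end{equation}
for all $h_1,h_2\in K(C)$. Indeed, $a$ is a square neither in $K(x)$ nor in its residue field.
The first fact shows that $h_1^2-ah_2^2$ has a pole at $x$ whenever $h_1$ or $h_2$ does. The second gives \eqref{equation:min} when both functions are regular at $x$.

Define $s_1=r_1$ and $s_j=s_{j-1}^2-ar_j^{2^{j-1}}$ for $2\leqslant j\leqslant m$. By \eqref{equation:min} and induction,
$$
v(s_m(x))=2^{m-1}\min_i v(r_i(x))
$$
for every closed point $x\in C$ of odd degree. The image of such a point in each $V_i$ also has odd degree.
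By condition $(1)$, the function $s_m$ satisfies the hypothesis of Lemma~\ref{lemma:curve} for the numbers $2^{m-1}\alpha$ and $2^{m-1}\beta$.
Moreover, a point $x$ of odd degree satisfies $v(s_m(x))\geqslant 2^{m-1}\beta$ if and only if $\eta(x)$ is small.
Points of even degree contribute nothing modulo $2$, so Lemma~\ref{lemma:curve} gives $\Phi(\eta_*\mathrm{div}(g))=0$. This proves Proposition\,B.

\appendix

\section{Motives of sums of cubic forms}
\label{section:sum}

Let $f(x_0,\ldots,x_r)$ and $g(y_0,\ldots,y_s)$ be cubic forms over a field, where $r,s\geqslant 1$.
Suppose that the hypersurfaces $Y=\{f=0\}\subset\mathbb{P}^r$ and $Y^\prime=\{g=0\}\subset\mathbb{P}^s$ are smooth.
By the Jacobian criterion, the cubic
$$
X=\big\{f(x)+g(y)=0\big\}\subset\mathbb{P}^{r+s+1}
$$
is also smooth. The geometry behind the following result is due to Shioda and Katsura \cite{ShiodaKatsura}, and it was applied to rational motives of cubics in \cite{Laterveer}.
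We include a proof because we have to control the denominators.

\begin{theorem}
\label{theorem:sum}
With coefficients in $\mathbb{Z}_{(2)}$, the motive $\pp(Y)\otimes\pp(Y^\prime)(1)$ is a direct summand of $\pp(X)$.
\end{theorem}

We use the following description of the projector \eqref{equation:projector}.

\begin{lemma}
\label{lemma:primitive}
Let $i\colon W\hookrightarrow\mathbb{P}^{m+1}$ be a smooth cubic hypersurface. Then $i_*\circ\pi_W=0$, and $\id-\pi_W$ factors through $i_*\colon\hh(W)\to\hh(\mathbb{P}^{m+1})$.
\end{lemma}

\begin{proof}
Write $\hh(\mathbb{P}^{m+1})=\bigoplus_jR(j)$. The non-zero components of $i_*$ are the classes $H^j\in\Hom(\hh(W),R(j))$ for $0\leqslant j\leqslant m$.
The correspondence $H^j\times H^{m-j}$ factors through the $j$-th component. Moreover, $H^j\circ\pi_W=0$, because $\deg(H^m)=3$.
\end{proof}

Let $\mathbf{P}$ be the blowup of $\mathbb{P}^{r+s+1}$ along the disjoint subspaces $\{y=0\}$ and $\{x=0\}$.
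It is a $\mathbb{P}^1$-bundle over $\mathbb{P}^r\times\mathbb{P}^s$, whose fiber over $(x,y)$ is the line of points $[\lambda x:\mu y]$.
The cubic $X$ meets the two subspaces transversally along $Y$ and $Y^\prime$. So the blowup $\psi\colon\widetilde{X}\to X$ of $Y\sqcup Y^\prime$ is the divisor
$$
\widetilde{X}=\big\{\lambda^3f(x)+\mu^3g(y)=0\big\}\subset\mathbf{P}.
$$
Its exceptional divisor is $B=(Y\times\mathbb{P}^s)\sqcup(\mathbb{P}^r\times Y^\prime)$. Let $e\colon B\hookrightarrow\widetilde{X}$ be the inclusion.
Set $Z=Y\times Y^\prime$, and let $J\subset\mathbf{P}$ be the preimage of $Z$. Then $J$ is a smooth divisor in $\widetilde{X}$, and we have a diagram
$$
\xymatrix{
J\ar@{^{(}->}[r]^{j}\ar[d]_{q}&\widetilde{X}\ar[d]^{\psi}\\
Z&X}
$$
in which $q$ is a $\mathbb{P}^1$-bundle. Set $M=\pp(Y)\otimes\pp(Y^\prime)(1)$. This is a direct summand of $\hh(Z)(1)$.
Let $\xi\colon M\to\hh(\widetilde{X})$ be the restriction of $j_*\circ q^*$, and let $\zeta\colon\hh(\widetilde{X})\to M$ be the composition of $q_*\circ j^*$ with the projection to $M$.

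\begin{lemma}
\label{lemma:three}
One has $\zeta\circ\xi=-3\cdot\id_M$.
\end{lemma}

\begin{proof}
In the exact sequence
$$
0\longrightarrow\mathcal{N}_{J/\widetilde{X}}\longrightarrow\mathcal{N}_{J/\mathbf{P}}\longrightarrow\mathcal{O}_{\mathbf{P}}(\widetilde{X})\big\vert_J\longrightarrow 0,
$$
the middle term is pulled back from $Z$, and the last term has degree $3$ on the fibers of $q$.
So $\mathcal{N}_{J/\widetilde{X}}$ has degree $-3$ on these fibers.
By the self-intersection formula, $q_*\circ j^*\circ j_*\circ q^*=q_*\circ c_1(\mathcal{N}_{J/\widetilde{X}})\circ q^*=-3$.
\end{proof}

\begin{lemma}
\label{lemma:descent}
One has $\psi^*\circ\psi_*\circ\xi=\xi$ and $\pi_X\circ\psi_*\circ\xi=\psi_*\circ\xi$.
\end{lemma}

\begin{proof}
Let $i$, $i^\prime$, $i_X$ be the embeddings of $Y$, $Y^\prime$, $X$ into their projective spaces.
The correspondence $\psi^*\circ\psi_*=(\psi\times\psi)^*\Delta_X$ is supported on $\widetilde{X}\times_X\widetilde{X}$, and it agrees with the diagonal away from $B\times B$.
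Hence $\psi^*\circ\psi_*-\id$ is the pushforward of a cycle on $B\times B$, so it factors through $e^*\colon\hh(\widetilde{X})\to\hh(B)(1)$.
The divisor $J$ meets each of $Y\times\mathbb{P}^s$ and $\mathbb{P}^r\times Y^\prime$ transversally in a section of $q$.
Therefore the two components of $e^*\circ j_*\circ q^*$ are $(\id\times i^\prime)_*$ and $(i\times\id)_*$.
Both vanish on $M$ by Lemma~\ref{lemma:primitive}. Thus $e^*\circ\xi=0$, which gives the first equality.

Since $J$ is the preimage of $Z$ in $\mathbf{P}$, flat base change shows that $(i_X)_*\circ\psi_*\circ j_*\circ q^*$ factors through
$(i\times i^\prime)_*\colon\hh(Z)(1)\to\hh(\mathbb{P}^r\times\mathbb{P}^s)(1)$, which vanishes on $M$.
So $(i_X)_*\circ\psi_*\circ\xi=0$, and the second equality follows from Lemma~\ref{lemma:primitive} applied to $X$.
\end{proof}

By Lemmas~\ref{lemma:three} and \ref{lemma:descent}, the morphism $\psi_*\circ\xi$ maps $M$ to $\pp(X)$ and has the left inverse $-\frac{1}{3}\zeta\circ\psi^*$. This proves Theorem~\ref{theorem:sum}.

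\begin{thebibliography}{99}

\bibitem{Brosnan}
P.~Brosnan, \emph{A short proof of Rost nilpotence via refined correspondences}, Doc.\ Math.\ \textbf{8} (2003), 69--78.

\bibitem{Carlson}
J.~Carlson, \emph{The varieties and the cohomology ring of a module}, J.\ Algebra \textbf{85} (1983), 104--143.

\bibitem{Cassels}
J.~W.~S.~Cassels, \emph{An embedding theorem for fields}, Bull.\ Austral.\ Math.\ Soc.\ \textbf{14} (1976), 193--198.

\bibitem{CGM}
V.~Chernousov, S.~Gille, A.~Merkurjev, \emph{Motivic decomposition of isotropic projective homogeneous varieties}, Duke Math.\ J.\ \textbf{126} (2005), 137--159.

\bibitem{CTIschebeck}
J.-L.~Colliot-Th\'el\`ene, F.~Ischebeck, \emph{L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}, C.\ R.\ Acad.\ Sci.\ Paris \textbf{292} (1981), 723--725.

\bibitem{Diaz}
H.~Diaz, \emph{Rost nilpotence and higher unramified cohomology}, arXiv:1807.08163, 2018.

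\bibitem{EKM}
R.~Elman, N.~Karpenko, A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Colloquium Publications \textbf{56}, American Mathematical Society, 2008.

\bibitem{Gille2010}
S.~Gille, \emph{The Rost nilpotence theorem for geometrically rational surfaces}, Invent.\ Math.\ \textbf{181} (2010), 1--19.

\bibitem{Gille2014}
S.~Gille, \emph{On Chow motives of surfaces}, J.\ Reine Angew.\ Math.\ \textbf{686} (2014), 149--166.

\bibitem{Kumallagov}
D.~Kumallagov, \emph{Uniform Rost nilpotence and birational motives}, preprint, arXiv:2609.20228, 2026.

\bibitem{Laterveer}
R.~Laterveer, \emph{Some cubics with finite-dimensional motive}, arXiv:1708.05671, 2017.

\bibitem{Ottem}
J.~C.~Ottem, \emph{A remark on cohomological and Chow decompositions of the diagonal}, preprint, arXiv:2611.31152, 2026.

\bibitem{ParimalaSuresh}
R.~Parimala, V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent.\ Math.\ \textbf{122} (1995), 83--117.

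\bibitem{RosenschonSawant}
A.~Rosenschon, A.~Sawant, \emph{Rost nilpotence and \'etale motivic cohomology}, Adv.\ Math.\ \textbf{330} (2018), 420--432.

\bibitem{Rost}
M.~Rost, \emph{The motive of a Pfister form}, preprint, 1998.

\bibitem{ShiodaKatsura}
T.~Shioda, T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math.\ J.\ \textbf{31} (1979), 97--115.

\end{thebibliography}
\end{document}
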